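\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\def\p{{\mathbb P}}
\def\zz{{\mathbb Z}}
\def\cc{{\mathbb C}}
\def\oc{{\mathcal O}}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\DeclareMathOperator{\hh}{H}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{dfs}{Definitions}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem*{nota}{Notation}

\begin{document}

\title{On $d$-uple Veronese embeddings in the Grassmannian $G(1,N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in any characteristic, the embeddings of $\p^n$, $n\geq6$, in a Grassmannian of lines whose Pl\"ucker degree $d$ is at most $n^2/4$, or at most $n^2$ if $n$ is large. Over $\cc$ we also treat $n\geq4$ and $d\leq7$, where the Horrocks--Mumford bundle appears. We obtain a bound of order $n^4$ for the degree in Hartshorne's conjecture in codimension $2$.
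\end{abstract}
\maketitle

\section*{Introduction}

Hartshorne's conjecture \cite{Ha} predicts that smooth subvarieties of codimension $2$ in $\p^n$ are complete intersections for $n\geq7$, or equivalently that rank-$2$ bundles on $\p^n$ split. After a twist, such a bundle $\E$ embeds $\p^n$ in a Grassmannian of lines $G(1,N)$, and the Pl\"ucker coordinates become forms of degree $d=c_1(\E)$. One can therefore ask how large $d$ must be for $\E$ not to split.

Sierra and Ugaglia \cite{SU} classified the embeddings with $d=2$ and found that $\E$ splits if $n\geq4$. Huh \cite{Huh} treated $d=3$, and Chiodera and Ellia \cite{CE} proved splitting for $d\leq5$ and $n\geq4$ (see \cite{ACM} for higher rank). In characteristic $0$, a general section of $\E$ vanishes on a smooth variety $Y$ with $\omega_Y=\oc_Y(e)$, $e=d-n-1$, so the results on subcanonical varieties also apply. Those of Ballico and Chiantini \cite{BC} give splitting for $d\leq6$ on $\p^4$ and $d\leq8$ on $\p^5$. Following Ran \cite{Ran}, Holme and Schneider \cite{HS} showed that $e\geq n+2$ if $n\geq6$ and $\E$ does not split. When $c_1^2<4c_2$, Schwarzenberger's conditions give much more for large $n$. In the remaining case $c_1^2\geq4c_2$, the best published bound we know is $e\geq(2n-4)\sqrt{n-1}-n$, due to Ellia, Franco and Gruson \cite{EFG}.

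In this paper we prove that, for $n\geq6$ and in any characteristic, a nef rank-$2$ bundle on $\p^n$ splits as soon as
\[
c_1\leq n^2/4\qquad\text{or}\qquad c_2\leq n^4/64 .
\]
If $c_1^2\geq4c_2$, or if $n$ is large, the condition $c_1\leq n^2$ is enough. Over $\cc$ we show that the least degree of a non-split embedding of $\p^4$ is $7$, and that only the Horrocks--Mumford bundle attains it. We also show that a smooth codimension $2$ subvariety of $\p^n$, $n\geq6$, of degree at most $n^2(n-1)^2/64$ is a complete intersection. Hartshorne's conjecture itself is not settled here.

The use of Segre classes together with Schwarzenberger's conditions comes from \cite{HS} and \cite{EFG}, and the use of multisecant lines through a point comes from \cite{Ran}. We add two geometric steps. The first shows that a destabilizing section vanishes to order $\fl{n/2}$ at some point. The second applies the positivity lemma of \cite{EFG} on the cones of multisecant lines, where the bundle is more unstable than on $\p^n$.

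Section 1 collects definitions and known results, and Section 2 describes the examples. Section 3 contains the inequalities between Chern classes. In Section 4 we deal with $\p^4$ and $\p^5$ and then prove the classification theorem.

\section{Preliminaries}

\begin{nota}
The ground field is algebraically closed, of any characteristic unless we say otherwise. Let $\E$ be a rank-$2$ bundle on $\p^n$, $n\geq2$, with Chern classes $c_1,c_2\in\zz$.\\
i) We write $h$ for the hyperplane class and $\xi$ for the class of the tautological quotient on $\p(\E)$. The bundle $\E$ is {\em nef} if $\xi$ is nef. Globally generated bundles are nef.\\
ii) The {\em Chern roots} $\alpha,\beta\in\cc$ are the roots of $x^2-c_1x+c_2$, with $\alpha\geq\beta$ when they are real. We put $\Delta=c_1^2-4c_2$ and $s_i=\sum_{a=0}^i\alpha^a\beta^{i-a}$, so that $\xi^{i+1}$ pushes forward to $s_ih^i$.\\
iii) We denote by $\F$ the twist of $\E$ with $c_1(\F)=-\varepsilon$, $\varepsilon\in\{0,1\}$. We put $c=c_2(\F)$ and $P(x)=x^2+\varepsilon x+c$. Then $\Delta=\varepsilon-4c$.
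\end{nota}

\begin{dfs}
Let $X\subset G(1,N)$ be the image of an embedding of $\p^n$, given by a rank-$2$ bundle $\E$ and an $(N+1)$-dimensional space $V\subset\hh^0(\E)$ generating it. Extending the terminology of \cite{SU}, we call $X$ a {\em $d$-uple Veronese embedding} if $c_1=d$. Its {\em class} is $b=c_2$. It is {\em Grassmannian linearly normal} if $V=\hh^0(\E)$. Every embedding is an isomorphic projection of a Grassmannian linearly normal one.
\end{dfs}

Let $k$ be the largest integer such that $\E(-k)$ has a non-zero section, and fix such a section $\sigma$. The bundle $\E$ is stable if $2k<c_1$ and semistable if $2k\leq c_1$. By maximality, $\sigma$ does not vanish on a divisor. If it vanishes nowhere then $\E$ splits. So, for a non-split bundle, the zero scheme $Z$ of $\sigma$ has pure codimension $2$ and degree
\[
z=c_2(\E(-k))=(k-\alpha)(k-\beta)>0 .
\]

We will use the following known results.

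\begin{thm}\label{plane}
A vector bundle on $\p^n$ splits if its restriction to one plane splits.
\end{thm}
\begin{proof}
This is due to Horrocks; see \cite[I, Theorem 2.3.2]{OSS}, whose proof works in any characteristic.
\end{proof}

\begin{thm}\label{real}
If $\E$ does not split and $\Delta\geq0$, then $k>\alpha$. In particular $\E$ is not semistable.
\end{thm}
\begin{proof}
Suppose that $\E$ is semistable. By \cite{Ma}, so is $\F_{|\Pi}$ for a general plane $\Pi$, and hence $h^2(\F_{|\Pi})=0$. Since $c\leq0$, we have $\chi(\F_{|\Pi})=2-\varepsilon-c>0$, so $\F_{|\Pi}$ has a non-zero section. Semistability forces $\varepsilon=0$ and prevents the section from vanishing on a curve. As $c\leq0$, it vanishes nowhere, and $\E$ splits by Theorem \ref{plane}. Therefore $2k>\alpha+\beta$, and $z>0$ gives $k>\alpha$.
\end{proof}

\begin{thm}[Schwarzenberger]\label{schw}
If $2\leq2j\leq n$, then $(2j)!/2$ divides the product $P(0)P(1)\cdots P(j-1)$.
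\end{thm}
\begin{proof}
Let $\gamma,\gamma'$ be the roots of $P$. Riemann--Roch on a linear $\p^{2j}$ gives
\[
\chi(\F_{|\p^{2j}}(-j))=\binom{\gamma+j}{2j}+\binom{\gamma'+j}{2j}
=(-1)^j\frac{2}{(2j)!}\prod_{i=0}^{j-1}P(i).\qedhere
\]
\end{proof}

\begin{thm}\label{known}
Over $\cc$, a stable rank-$2$ bundle on $\p^5$ is stable on a general hyperplane. On $\p^4$ there is no stable rank-$2$ bundle with Chern classes $(0,3)$, and one with Chern classes $(-1,4)$ is the Horrocks--Mumford bundle, up to a projectivity.
\end{thm}
\begin{proof}
See \cite{Ba}, \cite{BE} and \cite{DS,De} respectively.
\end{proof}

\begin{thm}\label{lef}
Let $L$ be a globally generated line bundle on a smooth complex projective variety $W$. Suppose that the associated morphism is semismall, i.e. the locus over which the fibres have dimension $i$ has dimension at most $\dim W-2i$, for all $i$. Then $\hh^q(W,\Omega^p_W\otimes L)=0$ for $p+q>\dim W$.
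\end{thm}
\begin{proof}
See \cite[Theorem 2.4]{EV} and \cite[\S2.1]{dCM}.
\end{proof}

\begin{thm}\label{burgess}
If $m$ is large enough, every non-trivial Dirichlet character modulo $m$ takes a value different from $0$ and $1$ at some prime $q\leq m^{1/6}$.
\end{thm}
\begin{proof}
This is the Burgess--Norton bound, which holds for every exponent larger than $1/(4\sqrt{\mathrm e})$; see \cite[Theorem 1.1]{Po}.
\end{proof}

\section{Examples}

The first two examples are the ones occurring in the classification.

\begin{ex}\label{join}
Let $a\geq a'\geq0$ and $d=a+a'>0$. The bundle $\oc(a)\oplus\oc(a')$ gives a $d$-uple Veronese embedding of class $aa'$, with $N+1=\binom{n+a}{n}+\binom{n+a'}{n}$. Its lines join corresponding points of the Veronese varieties $v_a(\p^n)$ and $v_{a'}(\p^n)$, placed in disjoint linear spaces. For $a'=0$ they are the rulings of a cone.
\end{ex}

\begin{ex}\label{hm}
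Let $\F$ be the Horrocks--Mumford bundle on $\p^4_\cc$, with Chern classes $(-1,4)$. The four independent sections of $\F(3)$ generate it exactly outside $25$ skew lines \cite{HM}, and $\F(4)$ is generated by its $35$ independent sections (see \cite{De,Hu}). We claim that $\F(4)$ gives a $7$-uple Veronese embedding of $\p^4$ in $G(1,34)$, of class $16$.

The degeneracy scheme of $\oc^{4}\to\F(3)$ has the expected codimension $3$, so it is Cohen--Macaulay of degree $5^3-2\cdot5\cdot10=25$. Hence it is reduced, and so smooth. It would be singular at a common zero of the four sections, so there is no such point. Thus the sextics $s\wedge t$, with $s\in\hh^0(\F(3))$ and $t\in\hh^0(\F(4))$, have no base point. Their products with linear forms are combinations of Pl\"ucker coordinates, and they embed $\p^4$.
\end{ex}

\begin{rem}\label{tango}
In characteristic $2$, a twist of Tango's indecomposable bundle on $\p^5$ \cite{Ta} is globally generated with Chern classes $(6,12)$. Its Chern roots are $3\pm\sqrt{-3}$. So the hypothesis $n\geq6$ in Theorem \ref{nef} cannot be dropped.
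\end{rem}

\section{Inequalities}

We begin with two lemmas on non-split bundles that are not stable. For such a bundle and every $j\geq0$ we have
\begin{equation}\label{twist}
c_1(\E(-k-j))\leq-2j,\qquad c_2(\E(-k-j))=z+j(2k-c_1)+j^2>0 .
\end{equation}
The first lemma replaces Ran's bound $z\geq n-1$ by a quadratic one.

\begin{lem}\label{mult}
If $\E$ is neither split nor stable, then $z\geq\fl{n/2}^2$.
\end{lem}
\begin{proof}
For $m\geq1$ let $Z_m$ be the closed set where $\sigma$ vanishes to order at least $m$. We claim that $Z_{m+1}$ meets every integral surface $S\subset Z_m$.

The $(m-1)$-jet of $\sigma$ vanishes along $S$, so its $m$-jet restricts to a section of $(S^m\Omega_{\p^n}\otimes\E(-k))_{|S}$ with zero set $Z_{m+1}\cap S$. By the Euler sequence, $S^m\Omega_{\p^n}$ is a subbundle of a sum of copies of $\oc(-m)$. We thus obtain finitely many sections of $\G=\E(-k-m)_{|S}$ whose common zero set is $Z_{m+1}\cap S$. The exterior product of any two of them is zero, because $\det\G$ is negative by \eqref{twist}. If they had no common zero, they would therefore generate a line subbundle $M\subset\G$. Since $M$ is then nef, we would get
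\[
c_2(\G)=M\cdot c_1(\G)-M^2\leq0,
\]
contrary to \eqref{twist}. This proves the claim.

Cutting with general linear spaces, we deduce that $\dim Z_{m+1}\geq\dim Z_m-2$ whenever $\dim Z_m\geq2$. As $\dim Z_1=n-2$, there is a point $x\in Z_m$ for $m=\fl{n/2}$. A general plane through $x$ meets $Z$ in a finite scheme of length $z$. Near $x$, this scheme is the intersection of two plane curves of multiplicity at least $m$. Hence $z\geq m^2$.
\end{proof}

The second lemma is a version of the construction of multisecant lines in \cite{Ran}. It needs no assumption on the singularities of $Z$.

\begin{lem}\label{cones}
Suppose that $\E$ is neither split nor stable, and let $p\notin Z$. For $0\leq j\leq n-1$ there are an integral projective variety $U_j$ of dimension $n-j$, a morphism $f_j:U_j\to\p^n$ and a section $\sigma_j$ of $f_j^*\E(-k-j)$ such that:\\
i) the image of $f_j$ is a cone with vertex $p$, and $f_j$ is finite over $\p^n\setminus\{p\}$;\\
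ii) the zeros of $\sigma_j$ lie in $f_j^{-1}(Z)$.
\end{lem}
\begin{proof}
Let $f_0:U_0\to\p^n$ be the blow-up of $p$, and put $\sigma_0=f_0^*\sigma$. Then $U_0$ is a $\p^1$-bundle over $T_0=\p^{n-1}$, and the exceptional divisor is a section $B_0$. We construct $U_j$ as the pull-back of this bundle by a finite morphism $T_j\to T_0$, with $T_j$ integral of dimension $n-1-j$. Then i) is automatic. Let $B_j$ be the section induced by $B_0$; it is contracted to $p$.

Suppose that $U_j$ and $\sigma_j$ are given, with $j\leq n-2$. By \eqref{twist},
\[
c_2(f_j^*\E(-k-j))\cdot(f_j^*h)^{n-j-2}>0 .
\]
Hence the zero locus of $\sigma_j$ is not empty, and it contains an integral closed subvariety $T_{j+1}$ of dimension $n-j-2$. By ii), $T_{j+1}$ does not meet $B_j$, so it is finite over $T_j$.

The $\p^1$-bundle $U_{j+1}=U_j\times_{T_j}T_{j+1}$ has a tautological section $R$, disjoint from $B_{j+1}$, on which the pull-back of $\sigma_j$ vanishes. The line bundles $\oc(R)$ and $f_{j+1}^*\oc(1)$ both have degree $1$ on the fibres and are trivial on $B_{j+1}$, so they are isomorphic. Dividing the pull-back of $\sigma_j$ by the equation of $R$ gives $\sigma_{j+1}$.
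\end{proof}

We now bring in positivity. For the application to subvarieties, we only assume it on a part of $\p^n$. Statement a) below goes back to \cite{HS}, and the case $j=0$ of \eqref{key} is the positivity lemma of \cite{EFG}.

\begin{prop}\label{pos}
Let $\E$ be a non-split rank-$2$ bundle on $\p^n$, and put $\nu=\fl{n/2}$. Let $Y\subset\p^n$ be an integral subvariety of dimension $r\geq\max\{4,\nu\}$ such that $\E_{|Y}$ is nef.\\
a) If $\Delta=-D<0$, then
\[
c_1\geq\sqrt D\,\cot\frac{\pi}{r+1}>\frac{r\sqrt D}{\pi},\qquad c_2>\frac{(r+1)^2D}{4\pi^2}.
\]
If the first inequality is strict, then $s_r>0$.\\
b) If $\E$ is not stable and $Y\not\subset Z$, then both Chern roots have real part larger than $\fl{r^2/4}$.\\
c) If $\Delta\geq0$ and $Y\not\subset Z$, then $c_1\geq2\sqrt{c_2}$ and $\sqrt{c_2}\geq\fl{(r+\nu)^2/4}$.
\end{prop}
\begin{proof}
a) Write $\alpha=\rho\,\mathrm e^{\sqrt{-1}\,\theta}$ with $0<\theta<\pi$. Then $c_1=2\rho\cos\theta$, $c_2=\rho^2$, $\sqrt D=2\rho\sin\theta$ and $s_i=\rho^i\sin((i+1)\theta)/\sin\theta$. Intersecting nef classes on $\p(\E_{|Y})$ gives $s_i\geq0$ for $i\leq r$. This forces $\theta\leq\pi/(r+1)$, and $s_r>0$ if this inequality is strict. The bounds follow from $\sin x<x$ and $\cot x\geq1/x-x/2$ for $0<x\leq1$.

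For b) and c), we first prove that
\begin{equation}\label{key}
s_m\geq(k+j)\,s_{m-1}\qquad\text{whenever } j\geq0,\ m\geq1,\ j+m=r .
\end{equation}
Apply Lemma \ref{cones} with $p\in Y\setminus Z$. The intersection $Y\cap f_j(U_j)$ has dimension at least $m$ at $p$, so it contains an integral subvariety $Y_1\ni p$ of dimension $m$. Choose an integral closed subvariety $Y'\subset U_j$ that maps onto $Y_1$ and is generically finite over it. Since $Y_1\not\subset Z$, the section $\sigma_j$ is not zero on $Y'$. It defines an effective divisor of class $\xi-(k+j)h$ on $\p(f_j^*\E_{|Y'})$. As $\xi$ is nef there, $\xi^m\cdot(\xi-(k+j)h)\geq0$, which is \eqref{key}.

Suppose that $\Delta<0$, and take $j=\fl{r/2}$, so that $m\geq2$. Since $m\theta<\pi$, we have $s_{m-1}>0$ and $\tan\theta\cot(m\theta)<1/m$. Therefore
\[
\frac{c_1}{2}+j\leq k+j\leq\frac{s_m}{s_{m-1}}=\frac{c_1}{2}\bigl(1+\tan\theta\cot(m\theta)\bigr)<\frac{c_1}{2}+\frac{c_1}{2m}.
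\]
This gives $c_1/2>jm=\fl{r^2/4}$, which is b) in this case.

Suppose now that $\Delta\geq0$, so that $k>\alpha$ by Theorem \ref{real}. For $m=1$, \eqref{key} gives $\beta\geq k+j-\alpha>0$. In particular $c_1\geq2\sqrt{c_2}$. Using $s_m=\alpha s_{m-1}+\beta^m=\beta s_{m-1}+\alpha^m$, we can rewrite \eqref{key} in two ways:
\begin{equation}\label{two}
(k+j-\alpha)\,s_{m-1}\leq\beta^m,\qquad(k+j-\beta)\,s_{m-1}\leq\alpha^m .
\end{equation}
As $s_{m-1}\geq m\beta^{m-1}$, the first one gives $\beta>jm$. Taking $j=\fl{r/2}$ completes b).

Finally, multiply the two inequalities \eqref{two}. The inequality between arithmetic and geometric means gives both $s_{m-1}^2\geq m^2c_2^{m-1}$ and $(k+j-\alpha)(k+j-\beta)\geq(\sqrt z+j)^2$. Together with Lemma \ref{mult}, we obtain
\[
\sqrt{c_2}\geq m(\sqrt z+j)\geq(r-j)(\nu+j).
\]
The choice $j=\fl{(r-\nu)/2}$ proves c).
\end{proof}

To use a), we need an explicit lower bound for $D$. Part ii) of the next lemma is essentially contained in \cite[\S3]{EFG}.

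\begin{lem}\label{primes}
Let $n\geq4$ and suppose that $\Delta$ is not a square. Write $\Delta=f^2\Delta_0$, where $f>0$ and $\Delta_0$ is the discriminant of $K={\mathbb Q}(\sqrt\Delta)$. Let $p$ be a prime.\\
i) If $p$ does not split in $K$ and $2p^t\leq n$, then $p^t$ divides $f$.\\
ii) If $p$ is inert in $K$ and $p<n$, then $p$ divides $f$.
\end{lem}
\begin{proof}
Let $\gamma$ be a root of $P$, so that $\zz[\gamma]$ is the order of conductor $f$. Let $v$ be the unique valuation of $K$ above $p$, with $v(p)=1$. Then $v(P(i))=2v(i-\gamma)$ for $i\in\zz$. It is enough to find an integer $i$ with $v(i-\gamma)\geq t$, taking $t=1$ in ii), since $(i-\gamma)/p^t$ is then integral.

i) Put $j=p^t$ with $t\geq1$. As $\binom{2j}{j}$ is even, Theorem \ref{schw} gives
\[
\sum_{i=0}^{j-1}v(i-\gamma)\geq v(j!).
\]
Let $i_0$ be the index of a largest term. For $i\neq i_0$ we have $v(i-\gamma)\leq v(i-i_0)$. So the other terms add up to at most
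\[
v\bigl(i_0!\,(j-1-i_0)!\bigr)\leq v((j-1)!)=v(j!)-t .
\]
Hence $v(i_0-\gamma)\geq t$.

ii) By i) we may assume that $p$ is odd. Theorem \ref{schw} with $2j=p+1$ gives an $i$ with $v(i-\gamma)>0$, and $v$ takes integer values because $p$ is inert.
\end{proof}

\begin{prop}\label{disc}
Let $n\geq6$ and $\Delta=-D<0$. Then $D\geq71$ if $c_1$ is odd, and $D\geq80$ if $c_1$ is even. Moreover $D\geq5n^2/8$, and $D\geq n^6$ if $n$ is large enough.
\end{prop}
\begin{proof}
We apply Theorem \ref{schw} with $j=3$. If $\varepsilon=1$, then $360$ divides $c(c+2)(c+6)$. For $0<c<18$, divisibility by $72$ leaves $c=6,12,16$, and these fail modulo $5$. If $\varepsilon=0$, then $360$ divides $c(c+1)(c+4)$. For $0<c<20$, divisibility by $72$ leaves $c=8$, which fails modulo $5$. This proves the first assertion, and also $D\geq5n^2/8$ for $n\leq10$.

Let $n\geq11$ and suppose that $D<5n^2/8$. Write $D=f^2D_0$ as in Lemma \ref{primes}, and let $\psi$ be the quadratic character of $K$. It has modulus $D_0\geq3$, and $\psi(-1)=-1$. Let $\Sigma$ be the set of primes $p\leq n/2$ that do not split in $K$. For $p\in\Sigma$, Lemma \ref{primes} shows that the $p$-part $f_p$ of $f$ satisfies $f_p\geq p$ and $pf_p>n/2$. Hence $f_p^2>n/2$. If $\Sigma$ had two elements, or if a prime between $n/2$ and $n$ were inert, we would get $D>3n^2/4$. So $\Sigma$ has at most one element, and
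\begin{equation}\label{res}
\psi(m)=1\quad\text{if $0<m<n$ and $m$ is prime to $D_0$ and to the elements of $\Sigma$.}
\end{equation}
We distinguish three cases.
\begin{enumerate}
\item[{\bf i)}] $\Sigma=\emptyset$. All prime factors of $D_0$ exceed $n/2$. Since $\psi(D_0-1)=-1$, we have $D_0>n$. Choose $u\equiv2$ or $3\pmod 6$ with $5n/8<u<n$. For $n\leq13$ we can take $u=9$, and for $n\geq14$ the interval contains five consecutive integers. Both $u$ and $u+1$ are composite and at most $n$, so they are prime to $D_0$.

Write $D_0=uw+w'$ with $0<w'<u$; then $0<w<n$. A prime factor $q$ of $D_0$ that divides one of $w,w'$ divides both. Since $2q>n$, this would give $w=w'=q$ and $D_0=q(u+1)$, which is impossible. So \eqref{res} applies to $u$, $w$ and $w'$, in contradiction with $\psi(w')=-\psi(uw)$.

\item[{\bf ii)}] $\Sigma=\{p\}$ with $p$ ramified. Here $D_0\leq D/f_p^2<5n/4$. If $D_0\leq n$, put $m=1$. Otherwise let $m$ be the largest power smaller than $n$ of a prime $q\in\{2,3\}\setminus\{p\}$, so that $m>n/4$. In both cases \eqref{res} applies to $m$ and $D_0-m$, in contradiction with $\psi(D_0-m)=-\psi(m)$.

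\item[{\bf iii)}] $\Sigma=\{p\}$ with $p$ inert. Again $D_0<5n/4$. All its prime factors exceed $n/2$, so $D_0$ is a prime, and $D_0\geq7$. If $p=2$, then $f>n/4$ and $D_0<10$. Thus $D_0=7$, but then $2$ splits. So $p\geq3$. The integers $m$ with $0<m<n$ and $0<D_0-m<n$ include three consecutive ones. For one of them, $p$ divides neither $m$ nor $D_0-m$, and we conclude as in ii).
\end{enumerate}
This proves that $D\geq5n^2/8$. In particular $D$ is large when $n$ is. Theorem \ref{burgess}, applied to the Kronecker symbol of $\Delta$, then gives an inert prime $q\leq D^{1/6}$ that does not divide $f$. By Lemma \ref{primes}, $q\geq n$.
\end{proof}

\section{Classification}

We first deal with $\p^4$ and $\p^5$. There we need the following extension of Le Potier's vanishing theorem to bundles that may not be ample.

\begin{lem}\label{van}
Let $\E$ be a globally generated rank-$2$ bundle on $\p^n_\cc$ with $c_2\neq0$ and $s_n>0$. Then $\hh^q(\E(-n-1))=0$ for $q\geq2$.
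\end{lem}
\begin{proof}
Let $\pi:W=\p(\E)\to\p^n$ be the projection and $L$ the tautological line bundle. A fibre of the morphism defined by $L$ is mapped injectively by $\pi$, and the pull-back of $\E$ to it has a trivial quotient line bundle. Since $c_2\neq0$, such a fibre has dimension at most $1$. The morphism is generically finite because $\xi^{n+1}=s_n>0$, so it is semismall. By Theorem \ref{lef}, $\hh^q(\Omega_W^n\otimes L)=0$ for $q\geq2$. In the sequence
\[
0\to\pi^*\Omega^n_{\p^n}\otimes L\to\Omega^n_W\otimes L\to\pi^*\Omega^{n-1}_{\p^n}\otimes\omega_\pi\otimes L\to0,
\]
the last term has no cohomology on the fibres of $\pi$. Hence $\hh^q(\Omega_W^n\otimes L)=\hh^q(\E(-n-1))$.
\end{proof}

\begin{prop}\label{p4}
A nef rank-$2$ bundle on $\p^4$ with $c_1\leq5$ splits. Over $\cc$, a globally generated rank-$2$ bundle on $\p^4$ with $c_1\leq7$ either splits or is, up to a projectivity, the bundle of Example \ref{hm}.
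\end{prop}
\begin{proof}
Let $\E$ be nef and non-split, with $c_1\leq7$. By Proposition \ref{pos}\,b) it is stable, so $\Delta<0$. Part a) gives
\[
0<4c-\varepsilon\leq c_1^2\tan^2(\pi/5)<0.53\,c_1^2 ,
\]
and $s_4>0$ because $\tan^2(\pi/5)$ is irrational. By Theorem \ref{schw}, $12$ divides $c(c+1+\varepsilon)$. The only possibilities for $(c_1,c)$ are therefore $(6,3)$, $(7,4)$ and $(7,6)$. This proves the first statement.

If $\E$ is globally generated over $\cc$, stability and Lemma \ref{van} give $\chi(\E(-5))\leq0$. On the other hand, by Riemann--Roch,
\[
\chi(\E(-5))=\frac{c(c+1)}{12}\ \text{ if } c_1=6,\qquad
\chi(\E(-5))=\frac{c(c-4)}{12}\ \text{ if } c_1=7 .
\]
Only $(7,4)$ remains, and we conclude by Theorem \ref{known}.
\end{proof}

\begin{prop}\label{p5}
Over $\cc$, a globally generated rank-$2$ bundle on $\p^5$ with $c_1\leq10$ splits.
\end{prop}
\begin{proof}
Suppose that $\E$ does not split. After a non-negative twist we may assume that $\E=\F(5)$. By Proposition \ref{pos}, $\E$ is stable and $0<4c-\varepsilon\leq(10-\varepsilon)^2/3$. Theorem \ref{schw} leaves $c\in\{4,6\}$ for $\varepsilon=1$ and $c\in\{3,8\}$ for $\varepsilon=0$. In these four cases the inequality is strict, so $s_5>0$. Stability and Lemma \ref{van} then give $\chi(\F(-1))\leq0$. By Riemann--Roch,
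\[
\chi(\F(-1))=\frac{c(c-2)}{8}\ \text{ if }\varepsilon=1,\qquad
\chi(\F(-1))=\frac{c(c-5)}{6}\ \text{ if }\varepsilon=0 .
\]
Hence $\varepsilon=0$ and $c=3$, which is excluded by Theorem \ref{known}.
\end{proof}

We turn to arbitrary dimension. Put
\[
\mu_n=\fl{\tfrac14\fl{3n/2}^2}.
\]
Then $\mu_n\sim9n^2/16$, and $2\mu_n>n^2$ for $n\geq6$.

\begin{thm}\label{nef}
Let $\E$ be a non-split nef rank-$2$ bundle on $\p^n$, $n\geq6$, in any characteristic. Then both Chern roots have real part larger than $n^2/8$, and
\[
c_1>\max\{18,\,n^2/4\},\qquad c_2>n^4/64 .
\]
There is an absolute constant $n_0$ such that, if $\Delta\geq0$ or $n\geq n_0$, then
\[
c_1\geq2\mu_n,\qquad c_2\geq\mu_n^2 .
\]
\end{thm}
\begin{proof}
We apply Proposition \ref{pos} with $Y=\p^n$. If $\Delta\geq0$, then $\E$ is not stable by Theorem \ref{real}, and all the assertions follow from b) and c).

Suppose that $\Delta=-D<0$. The real part of the roots is $c_1/2$, and $c_2>c_1^2/4$. By a) and Proposition \ref{disc},
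\[
c_1>\frac{n\sqrt D}{\pi}\geq\frac{\sqrt{5/8}}{\pi}\,n^2>\frac{n^2}{4}.
\]
Moreover $c_1\geq\sqrt D\cot(\pi/7)>2.07\sqrt D$. This exceeds $17$ when $c_1$ is odd and $18$ when $c_1$ is even, so $c_1\geq19$. For large $n$ we have $D\geq n^6$, and hence $c_1>n^4/\pi\geq2\mu_n$.
\end{proof}

\begin{thm}\label{class}
Let $X\subset G(1,N)$ be a Grassmannian linearly normal $d$-uple Veronese embedding of $\p^n$, $n\geq4$, of class $b$. Then $X$ is one of the varieties of Example \ref{join} in each of the following cases:\\
i) $d\leq5$;\\
ii) $n\geq6$, and either $d\leq\max\{18,n^2/4\}$ or $b\leq n^4/64$;\\
iii) $n\geq\max\{6,n_0\}$, and either $d<2\mu_n$ (for instance $d\leq n^2$) or $b<\mu_n^2$;\\
iv) the ground field is $\cc$, $n\geq5$ and $d\leq10$.\\
Over $\cc$, the only one with $n=4$ and $d\leq7$ that is not in Example \ref{join} is the variety of Example \ref{hm}.
\end{thm}
\begin{proof}
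The bundle $\E$ giving the embedding is globally generated, and $X$ is as in Example \ref{join} exactly when $\E$ splits. Cases ii) and iii) follow from Theorem \ref{nef}. In cases i) and iv), restrict $\E$ to a linear $\p^4$ or $\p^5$, and apply Proposition \ref{p4} or \ref{p5} together with Theorem \ref{plane}. The last assertion is Proposition \ref{p4}.
\end{proof}

\begin{rem}
Over $\cc$, the threshold $d=7$ on $\p^4$ is attained by Example \ref{hm}. By Remark \ref{tango}, the bound $c_1\leq5$ is optimal for globally generated bundles on $\p^4$ and $\p^5$ in characteristic $2$. For $n\geq7$, Hartshorne's conjecture asks for no bound at all, and we have not been able to pass the order $n^2$.

The difficulty lies entirely in the case where $\Delta$ is a square. Otherwise, Lemma \ref{primes} and Theorem \ref{burgess} give $|\Delta|\geq n^6$ for large $n$, whatever the sign of $\Delta$. So, for large $n$, a nef rank-$2$ bundle with $c_1\leq n^3$ has at least the Chern classes of a split bundle.
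\end{rem}

We close with the consequence for subvarieties of codimension $2$. No assumption on their equations is needed.

\begin{cor}
Let $Y\subset\p^n_\cc$, $n\geq6$, be a smooth subvariety of codimension $2$ that is not a complete intersection, and write $\omega_Y=\oc_Y(e)$. Then
\[
\deg Y>\frac{n^2(n-1)^2}{64},\qquad e>\frac{n(n-2)}{4}-n+1 .
\]
If $n$ is large enough, then $\deg Y>3n^4/10$ and $e>n^2$.
\end{cor}
\begin{proof}
By the theorems of Barth--Larsen and Serre (see \cite{Ha}), $Y$ is connected and subcanonical, and it is the zero scheme of a section $\tau$ of $\E(1)$, where $\E$ is a non-split rank-$2$ bundle with $c_1=e+n-1$. The bundle $\E_{|Y}=N_Y(-1)$ is a quotient of $T_{\p^n}(-1)_{|Y}$, so it is nef. In particular $c_1\geq0$ and $\deg Y=c_2+c_1+1>c_2$. We use Proposition \ref{pos} with $r=n-2$.

If $\Delta<0$, all the bounds follow from a) and Proposition \ref{disc}, since $5/(32\pi^2)>1/64$ and $\sqrt{5/8}/\pi>1/4$.

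If $\Delta\geq0$, we must check that $Y\not\subset Z$. We have $k>\alpha\geq0$, and $\tau$ does not vanish on a divisor, so $\tau$ is not a multiple of $\sigma$. Thus $\sigma\wedge\tau$ is a non-zero form of degree $c_1+1-k$. This degree is positive, because $\E$ does not split. It follows that
\[
z=(k-\alpha)(k-\beta)<(\beta+1)(\alpha+1)=\deg Y,
\]
and so $Y\not\subset Z$. Now c) gives
\[
\frac{c_1}{2}\geq\sqrt{c_2}\geq\fl{\tfrac14\bigl(n-2+\fl{n/2}\bigr)^2}.
\]
The right-hand side is at least $\fl{(n+1)^2/4}>n(n-1)/8$, and it is asymptotic to $9n^2/16$. All the assertions follow.
\end{proof}

\end{document}
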